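\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\numberwithin{prop}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tg}{tg}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title[Bloch--Kato pro-$p$ groups which do not split]
{Bloch--Kato pro-$p$ groups which do not split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pro-$p$ group is called Bloch--Kato if all of its closed subgroups have
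quadratic $\F_p$-cohomology. We construct, for every prime $p$, uncountably
many one-relator Bloch--Kato pro-$p$ groups in which no open subgroup is a
free pro-$p$ product or of elementary type. Thus the elementary type
conjecture does not extend from Galois groups to Bloch--Kato groups.
Moreover, every pro-$p$ group is a quotient of a Bloch--Kato group for which
inflation is injective in all degrees up to $p$.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
A basic problem in the combinatorial theory of pro-$p$ groups is to find
cohomological conditions which force a group to decompose. The model is the
characterization of free pro-$p$ groups by their cohomological dimension,
from which J-P.~Serre deduced that freeness passes to torsion free
overgroups of finite index (cf. \cite{ser:coho}). Th.~Weigel and
P.A.~Zalesski\u\i\ showed that a finitely generated pro-$p$ group which is
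virtually a free pro-$p$ product splits over a finite subgroup. In the
absence of torsion their result reads as follows
(cf. \cite[Cor.~B]{weza:virt}).

\begin{thm}[Weigel, Zalesski\u\i]
\label{thm:WZ}
If an open subgroup of a finitely generated torsion free pro-$p$ group $G$
is a non-trivial free pro-$p$ product, then so is $G$.
\end{thm}

A much stronger decomposition theorem holds in Galois theory. Let $K$ be a
field containing a primitive $p$-th root of unity, and let $G_K(p)$ be its
maximal pro-$p$ Galois group. I.~Efrat conjectured that, if $G_K(p)$ is
finitely generated, then it is of {\it elementary type}, i.e., it can be
built from $\Z_p$ and Demushkin groups by free pro-$p$ products and certain
semidirect products with $\Z_p$ (cf. \cite{efr:etc}). A proof has been given
in a recent preprint of P.~Pstr\k{a}gowski (cf. \cite{pst:etc}).

\begin{thm}[Pstr\k{a}gowski]
\label{thm:etc}
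If $K$ contains a primitive $p$-th root of unity and $G_K(p)$ is finitely
generated, then $G_K(p)$ is of elementary type.
\end{thm}

The proof uses valuations on $K$, and one may ask whether the decomposition
is forced by cohomology alone. By the norm residue theorem of M.~Rost and
V.~Voevodsky (cf. \cite{voe:bk}), the algebra $H^\bullet(H,\F_p)$ is
quadratic for every closed subgroup $H$ of $G_K(p)$. Pro-$p$ groups with
this property are called {\it Bloch--Kato pro-$p$ groups}
(cf. \cite{qua:bk}). The condition has appeared to be very restrictive. For
instance, I.~Snopce and P.A.~Zalesski\u\i\ proved that a right-angled Artin
pro-$p$ group is Bloch--Kato only if it is of elementary type
(cf. \cite{snza:raag}), and C.~Quadrelli pointed out that no finitely
generated Bloch--Kato group outside this class was known
(cf. \cite[\S 1]{qua:massey}). (For $p=2$ one has to disregard obvious
examples with torsion, such as $C_2\times C_2$.)

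We show that there are many.

\begin{thmA}
For every prime $p$ there exist $2^{\aleph_0}$ pairwise non-isomorphic
torsion free Bloch--Kato pro-$p$ groups, each with four generators and one
relation, in which no open subgroup is a non-trivial free pro-$p$ product,
and no open subgroup is of elementary type.
\end{thmA}

By Theorem~\ref{thm:etc}, which is used nowhere else in this paper, no open
subgroup of these groups is of the form $G_K(p)$ with $K$ as above.

Two further properties of $G_K(p)$ have been used to exclude groups from
Galois theory. One is the vanishing of triple Massey products
(cf. \cite{efma:massey}, \cite{mita:all}). The other is the {\it Kummerian
property}, a formal version of Hilbert's Theorem~90: for a suitable character
$\theta\colon G\to 1+p\Z_p$ the map $H^1(G,\Z_p(\theta))\to H^1(G,\F_p)$ is
surjective (cf. \cite{efqu:kummer}). Neither of them follows from the
Bloch--Kato property.

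\begin{corB}
\textup{(a)} The pro-$p$ group
$\langle\, x_1,x_2,x_3,u,v\mid [[x_1,x_2],x_3]=[u,v]\,\rangle$ is
Bloch--Kato, and has a triple Massey product which is defined and does not
contain $0$.

\noindent
\textup{(b)} For $p$ odd, the pro-$p$ group
$\langle\, x,u,v\mid x^p=[u,v]\,\rangle$ is Bloch--Kato, and is not
Kummerian for any $\theta$.
\end{corB}

The groups in Corollary~B are not new. The first one and its Massey product
are due to J.~Min\'a\v c and N.D.~T\^an (cf. \cite[\S 7]{mita:triple}). The
second one was introduced by D.~Kochloukova and P.A.~Zalesski\u\i\
(cf. \cite{koza:dem}), and was shown not to be Kummerian in
\cite{efqu:kummer}. Further groups which have quadratic cohomology and are
not Galois groups were found by S.~Blumer and C.~Quadrelli
(cf. \cite{blqu:var}). The new point is to control {\it all closed
subgroups}. This is done by the following more general theorem
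(cf. Thm.~\ref{thm:handles}).

\begin{thmC}
Let $F$ be a free pro-$p$ group of finite rank, and let $w_1,\ldots,w_k$ be
arbitrary elements of $F$. Then
\[
G=\langle\, F,u_1,v_1,\ldots,u_k,v_k\mid w_j=[u_j,v_j],\ 1\leq j\leq k\,\rangle
\]
is a Bloch--Kato pro-$p$ group of cohomological dimension at most $2$.
Moreover, the $\F_p$-cohomology of every closed subgroup of $G$ is
universally Koszul.
\end{thmC}

Universal Koszulity is a strengthening of the Koszul property which was
established for groups of elementary type in \cite{mppt:koszul}. Since the
elements $w_j$ are arbitrary, Theorem~C suggests that the Bloch--Kato
property puts no constraint on cohomology classes of small degree. Our last
result makes this precise (cf. Prop.~\ref{prop:degtwo},
Thm.~\ref{thm:univ}).

\begin{thmD}
Let $P$ be a pro-$p$ group.
\begin{itemize}
\item[(a)] There exist a Bloch--Kato pro-$p$ group $G$ and an epimorphism
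$G\to P$ such that $H^n(P,M)\to H^n(G,M)$ is injective for all $n\leq p$ and
all finite discrete $\F_p[P]$-modules $M$.
\item[(b)] If $P$ is finitely presented and injectivity is required only for
$n\leq 2$, then $G$ can be chosen finitely presented, with
$H^2(P,\F_p)\simeq H^2(G,\F_p)$.
\end{itemize}
\end{thmD}

For $p$ odd, (a) becomes false in degree $2p$ (cf. Remark~\ref{rem:sharp}).

The proof of Theorem~C rests on the fact that a finite cover of a surface of
positive genus has positive genus. Replacing $2$-cells by one-holed tori is
a device familiar from hyperbolization (cf. \cite[\S 3.4]{gro:hyp}).
Theorem~D is modelled on the theorem of D.M.~Kan and W.P.~Thurston
(cf. \cite{kath:hom}), and its part (a) is proved by means of a tower of
extensions with kernels of Heisenberg type.

Two questions are left open. The groups in Theorem~D(a) are not claimed to
be finitely generated, and we do not know whether there are finitely
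generated groups of cohomological dimension at least $3$ which are
Bloch--Kato and have the two properties in Theorem~A. We also do not know
whether Theorem~D(a) holds for $p<n<2p$.

\section{Preliminaries}
\label{s:prelim}
Unless stated otherwise, subgroups of pro-$p$ groups are closed, maps are
continuous, and presentations are taken in the category of pro-$p$ groups.
We put $[g,h]=ghg^{-1}h^{-1}$ and $H^n(G)=H^n(G,\F_p)$. By $\UU_n$ we denote
the group of upper unitriangular $n\times n$ matrices over $\F_p$.

\subsection{Groups of elementary type}
\label{ss:et}
The definitions in the literature differ in the Demushkin groups and the
semidirect products they admit. We need only the following property, which
is common to all of them: a non-trivial pro-$p$ group of elementary type is
a Demushkin group, or a non-trivial free pro-$p$ product, or a semidirect
product $\Z_p\rtimes H$ with $H$ possibly trivial. Here $G$ is a
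{\it Demushkin group} if $H^1(G)$ is finite, $H^2(G)\simeq\F_p$, and the cup
product on $H^1(G)$ is non-degenerate.

\subsection{Relations, cup products and the Euler characteristic}
\label{ss:cup}
Let $G=S/R$, where $S$ is a free pro-$p$ group of finite rank. The
presentation need not be minimal. One has the exact sequence
\begin{equation}
\label{eq:five}
0\longrightarrow H^1(G)\longrightarrow H^1(S)\longrightarrow H^1(R)^S
\overset{\tg}{\longrightarrow} H^2(G)\longrightarrow 0.
\end{equation}
For $a,b\in H^1(G)$ let $h\colon S\to\UU_3$ be a homomorphism with entries
$h_{12}=a$ and $h_{23}=b$. Then
$h_{13}(gg^\prime)=h_{13}(g)+a(g)b(g^\prime)+h_{13}(g^\prime)$. Hence
$h_{13}\vert_R\in H^1(R)^S$, and
\begin{equation}
\label{eq:tg}
\tg(h_{13}\vert_R)=-\,a\cup b.
\end{equation}

For a finitely presented pro-$p$ group $G$ put
$\chi_2(G)=1-\dim H^1(G)+\dim H^2(G)$. By a theorem of H.~Koch
(cf. \cite[Thm.~3.3.16]{nsw:coh}), $G$ has cohomological dimension at most
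$2$ if, and only if, $\chi_2(U)=|G:U|\cdot\chi_2(G)$ for all open subgroups
$U$ of $G$.

\subsection{Universally Koszul algebras}
\label{ss:koszul}
Let $A=\bigoplus_{n\geq 0}A_n$ be a graded-commutative algebra with
$A_0=\F_p$ which is generated by $A_1$. We allow $A_1$ to be infinite. The
algebra $A$ is {\it universally Koszul} if, for every subspace
$W\subseteq A_1$ and every $i\geq 0$, the graded space
$\Tor_i^A(\F_p,A/WA)$ is concentrated in degree $i$. Taking $W=A_1$ one sees
that $A$ is then Koszul. In particular $A$ is quadratic, since
$\Tor_2^A(\F_p,\F_p)$ is the space of minimal relations of $A$. The
following criterion goes back to A.~Conca (cf. \cite{con:univ},
\cite{mppt:koszul}).

\begin{lem}
\label{lem:colon}
Suppose that for every finite subspace $W\subseteq A_1$ and every
$b\in A_1\setminus W$ the ideal $J=\{\,z\in A\mid zb\in WA\,\}$ is generated
by $J_1=J\cap A_1$. Then $A$ is universally Koszul.
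\end{lem}

\begin{proof}
We use induction on $i$, the case $i=0$ being clear. As $\Tor$ commutes with
direct limits, it suffices to treat finite subspaces, and for these we use
induction on the dimension. For the zero subspace there is nothing to prove.
For $W^\prime=W\oplus\F_p b$, multiplication by $b$ yields an exact sequence
\[
0\longrightarrow A/J_1A\longrightarrow A/WA\longrightarrow
A/W^\prime A\longrightarrow 0,
\]
in which the first map has degree $1$. By the two induction hypotheses,
$\Tor_i^A(\F_p,A/WA)$ is concentrated in degree $i$, and
$\Tor_{i-1}^A(\F_p,A/J_1A)$ in degree $i-1$. The long exact sequence gives
the assertion for $W^\prime$.
\end{proof}

\section{Finitely presented Bloch--Kato groups}
\label{s:fp}

\subsection{Presentations with handles}
\label{ss:handles}
A presentation
\begin{equation}
\label{eq:pres}
G=\langle\, F,u_1,v_1,\ldots,u_k,v_k\mid w_j=[u_j,v_j],\ 1\leq j\leq k\,\rangle,
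\end{equation}
where $F$ is a free pro-$p$ group of finite rank $d\geq 0$ and
$w_1,\ldots,w_k\in F$, will be called a {\it presentation with handles}. The
number $1-d-k$ will be called its {\it characteristic}. It is important that
the $w_j$ are not required to lie in the Frattini subgroup of $F$.

\begin{prop}
\label{prop:open}
Let $G$ be given by \eqref{eq:pres}, and let $U$ be an open subgroup of
index $n$. Then $U$ has a presentation with handles of characteristic
$n(1-d-k)$.
\end{prop}

\begin{proof}
Let $Z$ be a connected CW-complex whose fundamental group is $F$, considered
as an abstract group. Let $T_1,\ldots,T_k$ be one-holed tori, and let $Y$ be
obtained from $Z$ by attaching $T_j$ along a map $\partial T_j\to Z$ which
represents $w_j$. Then $\Gamma=\pi_1(Y)$ has the presentation
\eqref{eq:pres} in the category of abstract groups. Subgroups of finite
index in a finitely generated pro-$p$ group are open
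(cf. \cite[Thm.~1.17]{ddms:ana}). Hence every abstract homomorphism from $F$
to a finite $p$-group is continuous, and $G$ is the pro-$p$ completion of
$\Gamma$. The preimage $\Delta$ of $U$ in $\Gamma$ has index $n$ and
contains a normal subgroup of $\Gamma$ of $p$-power index. Therefore $U$ is
the pro-$p$ completion of $\Delta$ (cf. \cite[\S\S 3.1, 3.2]{ribzal:prof}).

Let $Y^\prime\to Y$ be the covering associated with $\Delta$, and let
$Z^\prime$ be the preimage of $Z$. The fundamental groups $F_1,\ldots,F_m$
of the components of $Z^\prime$ are open subgroups of $F$ whose indices add
up to $n$. Pulling back the covering along the maps $T_j\to Y$ one obtains
$n$-fold covers of the $T_j$. Let $\Sigma_1,\ldots,\Sigma_{k^\prime}$ be all
the components of these covers. They are compact orientable surfaces with
non-empty boundary, and $Y^\prime$ is obtained by attaching them to
$Z^\prime$ along their boundaries. Capping off the boundary of $\Sigma_l$ by
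discs gives a branched cover of the torus. So, by the Riemann--Hurwitz
formula, $\Sigma_l$ has positive genus, and its interior contains a
one-holed torus $T^\prime_l$.

Let $\Sigma_l^\circ$ be obtained from $\Sigma_l$ by removing the interior of
$T^\prime_l$, and let $Y^\circ$ be the union of $Z^\prime$ and all
$\Sigma_l^\circ$ in $Y^\prime$. The surface $\Sigma_l^\circ$ is connected.
Collapsing it from the boundary component $\partial T^\prime_l$, one obtains
a deformation retraction onto a finite graph containing $\partial\Sigma_l$.
Hence $Y^\circ$ is connected, and is homotopy equivalent to a space obtained
from $Z^\prime$ by attaching finitely many vertices and edges. Thus
$\pi_1(Y^\circ)$ is the abstract free product of $F_1,\ldots,F_m$ and a free
group of finite rank. Its pro-$p$ completion $F^\prime$ is a free pro-$p$
group of finite rank $d^\prime$. By van Kampen's theorem,
\[
U=\langle\, F^\prime,u^\prime_1,v^\prime_1,\ldots,
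u^\prime_{k^\prime},v^\prime_{k^\prime}
\mid w^\prime_l=[u^\prime_l,v^\prime_l],\ 1\leq l\leq k^\prime\,\rangle,
\]
where $w^\prime_l\in F^\prime$ is represented by $\partial T^\prime_l$.

Finally, $\chi(\Sigma_l^\circ)=\chi(\Sigma_l)+1$ and
$\sum_l\chi(\Sigma_l)=-nk$. Together with Schreier's formula this gives
\[
1-d^\prime=\sum_{1\leq i\leq m}(1-\rk F_i)
+\sum_{1\leq l\leq k^\prime}\chi(\Sigma_l^\circ)=n(1-d)-nk+k^\prime,
\]
as required.
\end{proof}

For $G$ as in \eqref{eq:pres} let $V_j\subseteq H^1(G)$ be the
$2$-dimensional space of characters which vanish on $F$ and on $u_i$, $v_i$
for all $i\neq j$. For $a,b\in H^1(G)$ put
\[
\omega_j(a,b)=a(u_j)b(v_j)-a(v_j)b(u_j).
\]

\begin{prop}
\label{prop:cup}
Let $G$ be given by \eqref{eq:pres}.
\begin{itemize}
\item[(a)] There are classes $z_1,\ldots,z_k$ spanning $H^2(G)$ such that
$a\cup b=\omega_j(a,b)\,z_j$ for all $a\in V_j$ and $b\in H^1(G)$.
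\item[(b)] For every $b\in H^1(G)$ the space $H^2(G)$ is spanned by the
products $a\cup a^\prime$ with $a,a^\prime\in H^1(G)$ and $a\cup b=0$.
\item[(c)] $\chi_2(G)=1-d-k$, and $G$ has cohomological dimension at most
$2$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Write $G=S/R$, where $S$ is the free pro-$p$ group of rank $d+2k$
generated by $F$ and the $u_i$, $v_i$. Evaluation at the relators
$w_i^{-1}[u_i,v_i]$ embeds $H^1(R)^S$ in $\F_p^k$. Let $a\in V_j$ and
$b\in H^1(G)$. As $a$ vanishes on $F$, there is a homomorphism
$h\colon S\to\UU_3$ with $h_{12}=a$, $h_{23}=b$ and $h_{13}\vert_F=0$. Since
$w_i$ is a commutator in $G$, one has $b(w_i)=0$, and thus $h(w_i)=1$. The
matrix $h([u_i,v_i])$ is central with corner entry $\omega_i(a,b)$, which is
$0$ for $i\neq j$. So $h_{13}\vert_R$ is $\omega_j(a,b)$ times the $j$-th
unit vector $e_j$ of $\F_p^k$. As $\omega_j$ is non-zero on $V_j$, it
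follows that
\begin{equation}
\label{eq:relk}
H^1(R)^S=\F_p^k.
\end{equation}
By \eqref{eq:five} and \eqref{eq:tg}, the classes $z_j=-\tg(e_j)$ have the
required properties.

\noindent
(b) As $\dim V_j=2$, there is a non-zero $a\in V_j$ with $\omega_j(a,b)=0$.
Choose $a^\prime\in V_j$ with $\omega_j(a,a^\prime)=1$. Then $a\cup b=0$ and
$a\cup a^\prime=z_j$.

\noindent
(c) The formula for $\chi_2(G)$ follows from \eqref{eq:five} and
\eqref{eq:relk}. By Proposition~\ref{prop:open}, it applies also to every
open subgroup $U$, and gives $\chi_2(U)=|G:U|\cdot\chi_2(G)$. Now apply
Koch's theorem.
\end{proof}

\begin{thm}
\label{thm:handles}
Let $G$ be a pro-$p$ group which has a presentation with handles. Then
$H^\bullet(H)$ is universally Koszul for every closed subgroup $H$ of $G$.
In particular, $G$ is a Bloch--Kato pro-$p$ group.
\end{thm}

\begin{proof}
The algebra $A=H^\bullet(H)$ is the direct limit of the algebras
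$H^\bullet(U)$, where $U$ runs over the open subgroups containing $H$. By
Proposition~\ref{prop:cup}(c), $A_n=0$ for $n\geq 3$. Any two classes
$b\in A_1$ and $z\in A_2$ are restricted from a common $U$. So, by
Propositions~\ref{prop:open} and \ref{prop:cup}(b), $z$ is a sum of products
$aa^\prime$ with $a,a^\prime\in A_1$ and $ab=0$. Hence $A$ is generated by
$A_1$. Moreover, each ideal $J$ in Lemma~\ref{lem:colon} contains the
annihilator of $b$, and therefore satisfies $J_1A_1=A_2$. Thus $J$ is
generated by $J_1$, and the lemma applies.
\end{proof}

Together with Proposition~\ref{prop:cup}(c) this proves Theorem~C. We next
deduce Theorem~D(b) and Corollary~B.

\begin{prop}
\label{prop:degtwo}
Let $P=\langle\, F\mid w_1,\ldots,w_k\,\rangle$ with $k=\dim H^2(P)$, let
$G$ be given by \eqref{eq:pres}, and let $\pi\colon G\to P$ be the
epimorphism which kills all $u_j$ and $v_j$. Then $H^n(P,M)\to H^n(G,M)$ is
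injective for $n\leq 2$ and every finite discrete $P$-module $M$ of
$p$-power order, and $H^2(P)\simeq H^2(G)$.
\end{prop}

\begin{proof}
Inflation is always injective for $n\leq 1$. Let $1\to M\to E\to P\to 1$ be
an extension whose class vanishes on $G$. Then $\pi$ lifts to a homomorphism
$\phi\colon G\to E$. The elements $\phi(u_j)$ and $\phi(v_j)$ lie in the
abelian group $M$, and thus $\phi(w_j)=1$. Hence the composite $F\to G\to E$
factors through $P$ and splits the extension. The last assertion follows
since $\dim H^2(G)\leq k$.
\end{proof}

\begin{proof}[Proof of Corollary B]
Both groups are Bloch--Kato by Theorem~\ref{thm:handles}. We recall the
arguments for the remaining assertions.

\noindent
(a) Let $a_1,a_2,a_3$ be the characters dual to $x_1,x_2,x_3$ which vanish
on $u$ and $v$. Let $h$ be any homomorphism from the free pro-$p$ group on
the five generators to $\UU_4$ with superdiagonal $(a_1,a_2,a_3)$. Then
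$h([[x_1,x_2],x_3])$ is a non-trivial central element, while $h(u)$ and
$h(v)$ lie in the abelian group $[\UU_4,\UU_4]$. So $h$ respects the
relation modulo the centre, but never in $\UU_4$. By W.G.~Dwyer's criterion
(cf. \cite{dwy:massey}), $\langle a_1,a_2,a_3\rangle$ is defined and does
not contain $0$.

\noindent
(b) As $1+p\Z_p$ is torsion free, $\theta(x)=1$. If the group were
Kummerian, then, by Nakayama's lemma, a crossed homomorphism $c$ to
$\Z_p(\theta)$ could be prescribed arbitrarily on $x$, $u$, $v$. For
$c(x)=1$ and $c(u)=c(v)=0$ one obtains $p=c(x^p)=c([u,v])=0$, a
contradiction.
\end{proof}

\subsection{Indecomposability}
\label{ss:indec}
Let $F$ be free pro-$p$ on $x_1,\ldots,x_d$, $d\geq 1$. We identify
$\F_p[\![F]\!]$ with the ring of power series in the non-commuting variables
$X_i=x_i-1$, and denote its augmentation ideal by $I$. The Fox derivatives
of $w\in F$ are defined by $w-1=\sum_i D_i(w)X_i$. For $w\neq 1$ let $n$ be
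the integer with $w-1\in I^n\setminus I^{n+1}$. We call $w$ {\it full} if
$n\geq 3$ and the images of $D_1(w),\ldots,D_d(w)$ in $I^{n-1}/I^n$ are
linearly independent. For example, the left hand sides of both relations in
Corollary~B are full. Put
\[
G_w=\langle\, F,u,v\mid w=[u,v]\,\rangle.
\]

\begin{prop}
\label{prop:indec}
Let $w$ be full. Then no open subgroup of $G_w$ is a non-trivial free
pro-$p$ product, a Demushkin group, or a semidirect product $\Z_p\rtimes H$.
\end{prop}

\begin{proof}
Put $G=G_w$, and let $U$ be an open subgroup. As $w$ lies in the Frattini
subgroup of $F$, one has $\dim H^1(G)=d+2$. By
Proposition~\ref{prop:cup}(c), $G$ is torsion free and $\dim H^2(G)=1$.

Suppose that $U$ is a non-trivial free pro-$p$ product. By
Theorem~\ref{thm:WZ}, so is $G$. Since $H^2$ is additive on free products,
one of the two factors is free. Hence $G=C\amalg\langle t\rangle$ with
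$\langle t\rangle\simeq\Z_p$. Let $\tau\in H^1(G)$ be given by $\tau(C)=0$
and $\tau(t)=1$. Then $H^1(G)\cup\tau=0$, and
Proposition~\ref{prop:cup}(a) shows that $\tau(u)=\tau(v)=0$. As
$w-1\in I^n$, the group $G$ acts on $M=\F_p[\![F]\!]/I^n$, with $F$ acting
by left multiplication and $u$, $v$ acting trivially. By the universal
property of the free product, there is a crossed homomorphism
$\delta\colon G\to M$ with $\delta(C)=0$ and $\delta(t)=1$. Its reduction
modulo $I$ is $\tau$. Since $u$ and $v$ act trivially, $\delta([u,v])=0$.
As $D_i(w)\in I^{n-1}$, one obtains in $M$
\[
0=\delta(w)=\sum_{1\leq i\leq d}D_i(w)\,\delta(x_i)
=\sum_{1\leq i\leq d}\tau(x_i)\,D_i(w).
\]
Since $w$ is full, $\tau(x_i)=0$ for all $i$. So $\tau=0$, a contradiction.

Suppose that $U$ is a Demushkin group. The infinite Demushkin groups are the
Poincar\'e pro-$p$ groups of dimension $2$, and a pro-$p$ group of finite
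cohomological dimension with an open Poincar\'e subgroup is itself a
Poincar\'e group (cf. \cite[Ch.~I, \S 4.5]{ser:gal}). So $G$ is a Demushkin
group. However, every homomorphism $F\to\UU_3$ kills $w$, because
$w-1\in I^3$. By \eqref{eq:tg}, every $a\in H^1(G)$ with $a(u)=a(v)=0$
therefore satisfies $a\cup H^1(G)=0$. As $d\geq 1$, the cup product is
degenerate, a contradiction.

Suppose finally that $U=\Z_p\rtimes H$. The retract $H$ has finite total
cohomology, and the Hochschild--Serre spectral sequence shows that $U$ has
Euler characteristic $0$. But $\chi_2(U)=-d\cdot|G:U|\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $F$ be free pro-$p$ on $x$, $y$. For $\lambda\in\Z_p\setminus\{0,1\}$
put
\[
w_\lambda=[[[[[x,y],x],y],xy],xy^\lambda].
\]
Let $\bar D_x$, $\bar D_y$ denote the Fox derivatives followed by the
projection to $\F_p[\![F^{\ab}]\!]$. For $c\in[F,F]$ and $g\in F$ both
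satisfy $\bar D([c,g])=(1-g)\bar D(c)$. Hence
\[
\bar D_x(w_\lambda)=f\cdot(1-y),\qquad \bar D_y(w_\lambda)=f\cdot(x-1),
\]
where $f=(1-x)(1-y)(1-xy)(1-xy^\lambda)$. The components of degree $5$ of
these two series are linearly independent, and $w_\lambda-1\in I^6$. So
$w_\lambda$ is full. By Theorem~\ref{thm:handles},
Proposition~\ref{prop:indec} and \S\ref{ss:et}, the group $G=G_{w_\lambda}$
has the required properties.

It remains to count isomorphism classes. The group $G^{\ab}$ is free abelian
pro-$p$ on $x,y,u,v$. Put $\Lambda=\F_p[\![G^{\ab}]\!]$, and let $I_G$ be
the augmentation ideal of $\F_p[\![G]\!]$. The $\Lambda$-module
$\Lambda\otimes_{\F_p[\![G]\!]}I_G$ has four generators and one relation,
whose coefficients are the Fox derivatives of the relator. So the ideal
\[
\mathfrak{a}=(\,u-1,\ v-1,\ f\cdot(x-1),\ f\cdot(y-1)\,)\subseteq\Lambda
\]
is a Fitting ideal of this module, and depends only on $G$. The minimal
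primes over $\mathfrak a$ are the four ideals
$\mathfrak{p}_g=(u-1,v-1,g-1)$ with $g\in\{x,y,xy,xy^\lambda\}$, and
\[
\{\,h\in G^{\ab}\mid h-1\in\mathfrak{p}_g\,\}=\langle u,v,g\rangle.
\]
Thus $G$ determines four hyperplanes of $G^{\ab}\otimes_{\Z_p}\Q_p$ through
a common plane. In a suitable order their cross-ratio is $\lambda$. Hence at
most six values of $\lambda$ give groups isomorphic to $G$.
\end{proof}

\section{Cohomology classes of higher degree}
\label{s:higher}

\subsection{Saturated groups}
\label{ss:sat}
In this section a {\it module} is a discrete module annihilated by $p$. For
spaces $X$, $Y$ of cohomology classes we write $X\cdot Y$ for the span of
the cup products. We call a pro-$p$ group $G$ {\it saturated} if
\[
H^2(G,M)=H^1(G,M)\cdot H^1(G)
\]
for every finite $G$-module $M$.

\begin{prop}
\label{prop:sat}
Let $G$ be a saturated pro-$p$ group. Then $H^\bullet(H)$ is universally
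Koszul for every closed subgroup $H$ of $G$.
\end{prop}

\begin{proof}
We claim that $H^n(G,M)=H^{n-1}(G,M)\cdot H^1(G)$ for all $G$-modules $M$
and all $n\geq 2$. For $n=2$ this follows by passing to direct limits. For
$n>2$ embed $M$ in an acyclic module, with quotient $M^\prime$. The
connecting map $H^{n-1}(G,M^\prime)\to H^n(G,M)$ is surjective, and
connecting maps commute with multiplication by $H^1(G)$ from the right. So
the claim follows by induction.

Put $A=H^\bullet(H)$. The isomorphism in Shapiro's lemma is linear over
$H^\bullet(G)$, and so the claim holds also for $H$. Thus $A$ is generated
by $A_1$, and
\begin{equation}
\label{eq:gen}
H^n(H,M)=H^1(H,M)\cdot A_{n-1}
\end{equation}
for all $H$-modules $M$ and all $n\geq 1$.

Let $W$, $b$ and $J$ be as in Lemma~\ref{lem:colon}. Let $b_1,\ldots,b_s$ be
a basis of $W$, and put $b_0=b$. The classes $b_0,\ldots,b_s$ define an
extension of $H$-modules
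\[
0\longrightarrow\F_p\longrightarrow M\longrightarrow\F_p^{s+1}
\longrightarrow 0
\]
with connecting map $(z_0,\ldots,z_s)\mapsto\sum_i b_iz_i$. By the long
exact sequence, $J$ is the image of the $A$-linear map
$H^\bullet(H,M)\to A$ induced by the projection of $M$ onto the coordinate
with index $0$. As $J\cap A_0=0$, \eqref{eq:gen} shows that $J$ is generated
by $J_1$. So Lemma~\ref{lem:colon} applies.
\end{proof}

\subsection{Extensions of Heisenberg type}
\label{ss:heis}
Let $L$ be a free $\Z_p$-module of finite rank $m\geq 1$. Put $N=m(p-1)$ and
$B=L^N\oplus\Z_p^N$, and denote by $y_i\colon B\to L$ and
$t_i\colon B\to\Z_p$, $1\leq i\leq N$, the projections. The group $\GL(L)$
acts on $B$, diagonally on $L^N$ and trivially on $\Z_p^N$.

\begin{lem}
\label{lem:heis}
Let $1\to L\to C\to B\to 1$ be the central extension with class
$\sum_i y_i\cup t_i\in H^2(B,L)$. Then, for $j\leq p-1$, the inflation map
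$H^j(B)\to H^j(C)$ is surjective, and its kernel has a $\GL(L)$-invariant
complement.
\end{lem}

\begin{proof}
Put $L^\vee=\Hom(L,\F_p)$, and let $\phi_1,\ldots,\phi_m$ be a basis of
$L^\vee$. Then $H^\bullet(B)$ is the exterior algebra on the classes
$\phi_l y_i$ and $t_i$. The second page of the Hochschild--Serre spectral
sequence is $E_2^{s,r}=H^s(B)\otimes\bigwedge^rL^\vee$. Up to sign, $d_2$ is
the derivation which vanishes on $H^\bullet(B)$ and maps $\phi\in L^\vee$ to
\[
q(\phi)=\sum_{1\leq i\leq N}(\phi y_i)\,t_i.
\]
We claim that
\begin{equation}
\label{eq:vanish}
E_3^{s,r}=0\qquad\text{for } r\geq 1,\ s+r\leq p-1.
\end{equation}

Divide $\{1,\ldots,N\}$ into sets $I_1,\ldots,I_m$ of size $p-1$. Give
weight $1$ to the generators $\phi_ly_i$ with $i\notin I_l$, and weight $0$
to all other generators of $E_2$. Then $d_2$ does not decrease the weight,
and its weight preserving part maps $\phi_l$ to
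$q_l=\sum_{i\in I_l}(\phi_ly_i)\,t_i$. The filtration by weight is finite,
so it suffices to prove the vanishing for this simpler differential. Let
$\Omega_l$ be the exterior algebra on the $2(p-1)$ generators occurring in
$q_l$. The simpler complex is the tensor product of the two-term complexes
$q_l\colon\Omega_l\,\phi_l\to\Omega_l$ and an exterior algebra with zero
differential. By the K\"unneth formula, it remains to show that
multiplication by $q_l$ is injective on $\Omega_l$ in all degrees
$s\leq p-2$.

Let $e$ denote this multiplication. Let $f=\sum_{i\in I_l}f_i$, where $f_i$
deletes the factor $(\phi_ly_i)\,t_i$ from a monomial containing it, and
kills all other monomials. Then $ef-fe$ acts in degree $s$ as the scalar
$s-(p-1)=s+1\in\F_p$. If $z$ has degree $s\leq p-2$ and $ez=0$, induction on
$\nu$ gives
\[
ef^\nu z=\nu\,(s+2-\nu)\,f^{\nu-1}z .
\]
The coefficient is non-zero for $1\leq\nu\leq s+1$, and $f^{s+1}z=0$ for
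reasons of degree. By descending induction, $z=0$. This proves
\eqref{eq:vanish}.

Let $j\leq p-1$. By \eqref{eq:vanish}, $H^j(C)=E_\infty^{j,0}=E_3^{j,0}$.
So inflation is surjective, and its kernel is the image of the map
$H^{j-2}(B)\otimes L^\vee\to H^j(B)$ given by $q$. This map is a morphism of
polynomial representations of the algebraic group $\GL(L^\vee)$, and the
homogeneous components of $H^j(B)$ have degree at most $j<p$. Polynomial
representations of degree less than $p$ are semisimple
(cf. \cite[\S 2.6]{gre:poly}). Hence the image has an invariant complement.
\end{proof}

\begin{prop}
\label{prop:step}
Let $G$ be a pro-$p$ group, let $M_0$ be a finite $G$-module, and let
$\zeta\in H^2(G,M_0)$. Then there is an epimorphism of pro-$p$ groups
$G^\prime\to G$ with the following properties.
\begin{itemize}
\item[(a)] The inflation of $\zeta$ lies in
$H^1(G^\prime,M_0)\cdot H^1(G^\prime)$.
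\item[(b)] $H^n(G,M)\to H^n(G^\prime,M)$ is injective for all $n\leq p$ and
all finite $G$-modules $M$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1:} The class $\zeta$ is inflated from the class of an extension
$E$ of a finite quotient $Q$ of $G$ by $M_0$. Write $Q=S/R$ with $S$ a
non-trivial free pro-$p$ group of finite rank, and put $L=R^{\ab}$. This is
a free $\Z_p$-module of finite rank $m\geq 1$ on which $G$ acts through $Q$.
Let $\xi\in H^2(G,L)$ be inflated from the class of the extension $S/[R,R]$.
A lift $S\to E$ of the map $S\to Q$ induces a $G$-homomorphism $L\to M_0$
which carries $\xi$ to $\zeta$.

\noindent
{\bf Step 2:} Let $B$ be as above, and put $H=B\rtimes G$. The maps $y_i$
extend to crossed homomorphisms $H\to L$, and the maps $t_i$ to
homomorphisms $H\to\Z_p$, all vanishing on $G$. Let $G^\prime$ be the
extension of $H$ by $L$ with class
\[
\sum_{1\leq i\leq N}y_i\cup t_i-\xi\in H^2(H,L).
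\]
This class vanishes on $G^\prime$, i.e., $\xi=\sum_iy_i\cup t_i$ in
$H^2(G^\prime,L)$. Applying the map $L\to M_0$ one obtains (a). The kernel
of $G^\prime\to G$ is the group $C$ of Lemma~\ref{lem:heis}.

\noindent
{\bf Step 3:} Let $M$ be a finite $G$-module. The map $G^\prime\to H$
induces a morphism between the Hochschild--Serre spectral sequences
\begin{align*}
E_2^{i,j}(H)&=H^i(G,H^j(B)\otimes M)\Longrightarrow H^{i+j}(H,M),\\
E_2^{i,j}(G^\prime)&=H^i(G,H^j(C)\otimes M)\Longrightarrow
H^{i+j}(G^\prime,M).
\end{align*}
In the first one, all differentials starting in a row $j\leq p-1$ vanish. To
see this we use Lieberman's trick (cf. \cite{sah:split}). Let
$\lambda\in\Z_p^\times$ be a primitive root modulo $p$. Multiplication by
$\lambda$ on $B$ and the identity on $G$ define an automorphism of $H$,
which acts on row $j$ as the scalar $\lambda^j$. So a differential from row
$j$ to a row $j^\prime<j$ vanishes unless $p-1$ divides $j-j^\prime$. For
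$j\leq p-1$ this leaves only $j^\prime=0$. The differentials into row $0$
vanish because $H\to G$ has a section.

\noindent
{\bf Step 4:} By Lemma~\ref{lem:heis}, $H^j(B)\to H^j(C)$ is a split
epimorphism of $G$-modules for $j\leq p-1$. Hence
$E_2^{i,j}(H)\to E_2^{i,j}(G^\prime)$ is surjective for these $j$, and, by
Step~3, all elements of $E_2^{i,j}(G^\prime)$ with $j\leq p-1$ are permanent
cycles. A differential ending in position $(n,0)$ starts in a row
$j\leq n-1$. So $E_2^{n,0}(G^\prime)=E_\infty^{n,0}(G^\prime)$ for
$n\leq p$, which is (b).
\end{proof}

\subsection{Saturated covers}
\label{ss:cover}
In view of Proposition~\ref{prop:sat}, the following theorem implies
Theorem~D(a).

\begin{thm}
\label{thm:univ}
For every pro-$p$ group $P$ there exist a saturated pro-$p$ group $G$ and an
epimorphism $G\to P$ such that $H^n(P,M)\to H^n(G,M)$ is injective for all
$n\leq p$ and all finite $P$-modules $M$.
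\end{thm}

\begin{proof}
Call an epimorphism {\it admissible} if it has property (b) of
Proposition~\ref{prop:step}. A composite of admissible epimorphisms is
admissible. Since the cohomology of an inverse limit is the direct limit of
the cohomology groups, the limit of an inverse system of admissible
epimorphisms maps admissibly onto each of its terms.

Well-order the set of pairs $(M_0,\zeta)$, where $M_0$ runs over
representatives of the isomorphism classes of finite $P$-modules and
$\zeta\in H^2(P,M_0)$. Apply Proposition~\ref{prop:step} successively to the
inflations of these classes, and take inverse limits at limit ordinals. This
yields an admissible epimorphism $P^+\to P$ such that the inflation of every
such $\zeta$ lies in $H^1(P^+,M_0)\cdot H^1(P^+)$.

Put $P_0=P$, $P_{i+1}=P_i^+$ and $G=\varprojlim P_i$. Then $G\to P$ is
admissible. Every finite $G$-module $M_0$, together with a given class in
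$H^2(G,M_0)$, is inflated from some $P_i$, and the class becomes a sum of
products on $P_{i+1}$. Hence $G$ is saturated.
\end{proof}

\begin{rem}
\label{rem:sharp}
Let $p$ be odd, and let $G$ be a Bloch--Kato pro-$p$ group. Every
$z\in H^2(G)$ is a sum of products $a\cup b$ of classes of degree $1$. These
products commute and have square $0$, so $z^p=0$. On the other hand, a
generator of $H^2(C_p)$ is not nilpotent. Thus Theorem~D(a) fails for
$P=C_p$ and $n=2p$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{blqu:var}
S.~Blumer and C.~Quadrelli, \emph{Variations of Demushkin groups that are
not absolute Galois groups}, preprint (2026), arXiv:2603.15464.

\bibitem{con:univ}
A.~Conca, \emph{Universally Koszul algebras}, Math. Ann. \textbf{317}
(2000), 329--346.

\bibitem{ddms:ana}
J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann, and D.~Segal, \emph{Analytic
pro-$p$ groups}, 2nd ed., Cambridge University Press, Cambridge, 1999.

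\bibitem{dwy:massey}
W.~G. Dwyer, \emph{Homology, Massey products and maps between groups},
J. Pure Appl. Algebra \textbf{6} (1975), 177--190.

\bibitem{efr:etc}
I.~Efrat, \emph{The Elementary Type Conjecture for maximal pro-$p$ Galois
groups}, preprint (2025), arXiv:2509.10168.

\bibitem{efma:massey}
I.~Efrat and E.~Matzri, \emph{Triple Massey products and absolute Galois
groups}, J. Eur. Math. Soc. \textbf{19} (2017), 3629--3640.

\bibitem{efqu:kummer}
I.~Efrat and C.~Quadrelli, \emph{The Kummerian property and maximal pro-$p$
Galois groups}, J. Algebra \textbf{525} (2019), 284--310.

\bibitem{gre:poly}
J.~A. Green, \emph{Polynomial representations of $\GL_n$}, Lecture Notes in
Math., vol. 830, Springer-Verlag, Berlin, 1980.

\bibitem{gro:hyp}
M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, Math. Sci. Res.
Inst. Publ., vol.~8, Springer, New York, 1987, pp.~75--263.

\bibitem{kath:hom}
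D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the homology
of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem{koza:dem}
D.~H. Kochloukova and P.~A. Zalesskii, \emph{Free-by-Demushkin pro-$p$
groups}, Math. Z. \textbf{249} (2005), 731--739.

\bibitem{mppt:koszul}
J.~Min\'a\v c, M.~Palaisti, F.~W. Pasini, and N.~D. T\^an, \emph{Enhanced
Koszul properties in Galois cohomology}, Res. Math. Sci. \textbf{7} (2020),
arXiv:1811.09272.

\bibitem{mita:all}
J.~Min\'a\v c and N.~D. T\^an, \emph{Triple Massey products vanish over all
fields}, J. London Math. Soc. \textbf{94} (2016), 909--932.

\bibitem{mita:triple}
\bysame, \emph{Triple Massey products and Galois theory}, J. Eur. Math. Soc.
\textbf{19} (2017), 255--284.

\bibitem{nsw:coh}
J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of number
fields}, 2nd ed., Springer-Verlag, Berlin, 2008.

\bibitem{pst:etc}
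P.~Pstr\k{a}gowski, \emph{The Elementary Type Conjecture is true}, preprint
(2026), arXiv:2612.34634.

\bibitem{qua:bk}
C.~Quadrelli, \emph{Bloch--Kato pro-$p$ groups and locally powerful groups},
Forum Math. \textbf{26} (2014), 793--814.

\bibitem{qua:massey}
\bysame, \emph{Massey products in Galois cohomology and the elementary type
conjecture}, J. Number Theory \textbf{258} (2024), 40--65.

\bibitem{ribzal:prof}
L.~Ribes and P.~A. Zalesskii, \emph{Profinite groups}, Springer-Verlag,
Berlin, 2000.

\bibitem{sah:split}
C.-H. Sah, \emph{Cohomology of split group extensions}, J. Algebra
\textbf{29} (1974), 255--302.

\bibitem{ser:coho}
J-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis},
Topology \textbf{3} (1965), 413--420.

\bibitem{ser:gal}
\bysame, \emph{Galois cohomology}, Springer-Verlag, Berlin, 1997.

\bibitem{snza:raag}
I.~Snopce and P.~A. Zalesskii, \emph{Right-angled Artin pro-$p$ groups},
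Bull. Lond. Math. Soc. \textbf{54} (2022), 1904--1922.

\bibitem{voe:bk}
V.~Voevodsky, \emph{On motivic cohomology with $\mathbf{Z}/l$-coefficients},
Ann. of Math. (2) \textbf{174} (2011), 401--438.

\bibitem{weza:virt}
Th.~Weigel and P.~A. Zalesski\u\i, \emph{Virtually free pro-$p$ products},
arXiv:1305.4887.

\end{thebibliography}
\end{document}
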